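\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}\def\Q{\mathbb{Q}}\def\G{\mathbb{G}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}
\def\eps{\varepsilon}\def\be{\mathbf{e}}\def\tr{\operatorname{tr}}

\begin{document}

\title{Riesz Bases of Exponentials on Polytopes with Symmetric Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension, a centrally symmetric convex polytope with centrally symmetric facets has a Riesz basis of exponentials. Earlier constructions required the polytope to be a zonotope or to satisfy an arithmetic condition, such as multi-tiling by a lattice. We also check that no other convex body has such a basis, so the result completes the classification of convex bodies with a Riesz basis of exponentials.
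\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which convex bodies $\Omega\subset\R^d$ have a Riesz basis of exponentials.

For orthogonal bases the answer is the one predicted by Fuglede \cite{F}: Lev and Matolcsi \cite{LM} proved that a convex body has an orthogonal basis of exponentials exactly when it tiles by translations. Such a body is a centrally symmetric polytope with centrally symmetric facets (see also \cite{Ko1,GfL}), but most polytopes with these symmetries do not tile.

Write $e_\lambda(x)=e^{2\pi i\langle\lambda,x\rangle}$ and $E(\Lambda)=\{e_\lambda:\lambda\in\Lambda\}$ for $\Lambda\subset\R^d$. This system is a {\bf Riesz basis} of $L^2(\Omega)$ if $\{c_\lambda\}\mapsto\sum c_\lambda e_\lambda$ is an isomorphism from $\ell^2(\Lambda)$ onto $L^2(\Omega)$. Equivalently, $f\mapsto\hat f|_\Lambda$ is an isomorphism from $L^2(\Omega)$ onto $\ell^2(\Lambda)$.

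Kozma and Nitzan \cite{KN,KNd} constructed such bases for finite unions of axis-parallel boxes. Grepstad and Lev \cite{GeL} and Kolountzakis \cite{Ko} did so for bounded sets that multi-tile by a lattice, and Cabrelli and Carbajal \cite{CC} for admissible unbounded multi-tiles. The frequencies in \cite{Ko,CC} form finitely many cosets of a lattice, and bases of this form exist only for multi-tiles \cite{AAC,CC}. After work of Lyubarskii and Rashkovskii \cite{LR} in the plane, Debernardi and Lev \cite{DL} treated all zonotopes, that is, the convex polytopes whose faces of \emph{every} dimension are centrally symmetric.

In the other direction, the first set without a Riesz basis of exponentials was found by Kozma, Nitzan and Olevskii \cite{KNO}. Recently Wan \cite{W} excluded balls and convex polytopes having a facet parallel to no other facet, and Ortega-Cerd\`a \cite{OC} excluded triangles and convex bodies with $C^2$ boundary.

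We prove the following existence theorem.

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$ be a convex polytope with nonempty interior. If
\begin{enumerate}
\item[(i)] $\Omega$ is centrally symmetric,
\item[(ii)] every facet of $\Omega$ is centrally symmetric,
\end{enumerate}
then there is $\Lambda\subset\R^d$ such that $E(\Lambda)$ is a Riesz basis of $L^2(\Omega)$.
\end{theorem}

For $d\le3$ these polytopes are zonotopes, and the statement is in \cite{DL}. For $d\geq4$ the class is larger. It contains, for instance, the regular $120$-cell, whose facets are dodecahedra and whose $2$-faces are pentagons. The induction in \cite{DL}, which adds one segment at a time, cannot reach such a polytope.

In the last section we verify that the hypotheses are necessary, which gives the full answer.

\begin{theorem}\label{char}
A convex body in $\R^d$ has a Riesz basis of exponentials if and only if it is a centrally symmetric polytope with centrally symmetric facets.
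\end{theorem}

By a theorem of M\"urner \cite{Mu}, these are exactly the convex polytopes that can be dissected and reassembled into a cube by translations (compare \cite{LL}). So, for convex bodies, equidecomposability plays for Riesz bases the role that tiling plays for orthogonal ones.

The proof of Theorem \ref{main} starts from the Vandermonde construction for multi-tiles, as in \cite{CC}, and the folding of \cite{KN}. With respect to a fine lattice, $\Omega$ is a multi-tile up to an excess $U$ and a deficit $V$. We show that perturbing the frequencies lets us translate $U$ over $V$ and cancel the overlap, any finite number of times. The difficulty is that the \emph{whole} overlap must be cancelled, so we are not free to make the cuts that a dissection requires. We overcome this by removing the facet directions one at a time, until only unions of boxes are left.

Section \ref{Pre} introduces the dissections and the cancellation moves. Section \ref{Can} contains the geometric part of the argument. Theorem \ref{main} is proved in Section \ref{Rie}, and its converse in Section \ref{Con}.

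\section{Preliminaries}\label{Pre}

We assume $d\ge2$ and, except when speaking of faces or chains, ignore null sets. We write $\tau_gf=f(\cdot-g)$, and $f^L=\sum_{l\in L}\tau_lf$ for the periodization of $f$ along a discrete group $L$. We use two known theorems.

\begin{theorem}[{\cite[Theorem 2]{KNd}}]\label{KN}
A finite union of axis-parallel boxes in $[0,1]^d$ has a Riesz basis $E(\Lambda)$ with $\Lambda\subset\Z^d$.
\end{theorem}

\begin{theorem}[\cite{Be}]\label{Beh}
There are subsets of $\{1,\dots,n\}$ with $n^{1-o(1)}$ elements and no three-term arithmetic progression.
\end{theorem}

Also, if $a_0$ is a continuous, piecewise polynomial, compactly supported function on $\R$, then $\hat a_0(\xi)=O(\xi^{-2})$, and Poisson's formula gives
\begin{equation}\label{poisson}
\sum_{k\in\Z}a_0(z+kh)=h^{-1}\int a_0+O(h).
\end{equation}

Until the end of Section \ref{Rie}, $\Omega=-\Omega$ is as in Theorem \ref{main}. Let $\cA$ contain one normal vector for each pair of opposite facets. After a linear change of variables, $\cA$ contains the standard basis $\cA_0=\{\be_1,\dots,\be_d\}$. We may suppose $\cA\ne\cA_0$, since otherwise $\Omega$ is a box.

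\subsection{Balanced functions}

Let $\cA_0\subset\cB\subset\cA$. A {\bf $\cB$-polytope} is a set of the form $\{x:a_\mu\le\langle x,\mu\rangle\le b_\mu \text{ for all }\mu\in\cB\}$. A {\bf $\cB$-set} is a finite union of these, and a {\bf $\cB$-function} is an integer combination of their indicators. Let $\Gamma$ be the group of maps $x\mapsto\pm x+g$, acting on functions by $\gamma f=f\circ\gamma^{-1}$, and put $\iota(x)=-x$.

\begin{definition}
A function is {\bf $\cB$-balanced} if it is a finite sum $\varphi_0+\sum_i(1-\gamma_i)\varphi_i$, where $\varphi_0$ is an $\cA_0$-function, the other $\varphi_i$ are $\cB$-functions, and $\gamma_i\in\Gamma$.
\end{definition}

\begin{remark}\label{fund}
Every full lattice $L$ has a fundamental domain $D$ which is an $\cA_0$-set: cover $\R^d/L$ by finitely many small boxes and discard the overlaps. If $\varphi^L=0$, then $\varphi=\sum_l(1-\tau_{-l})(\varphi\chi_{D+l})$. Hence a $\cB$-function with the same periodization as a $\cB$-balanced function is $\cB$-balanced.
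\end{remark}

Hypothesis (ii) is used only in the next lemma. Its proof is the usual acyclic carrier argument; see \cite{Du} for the homological approach to dissections.

\begin{lemma}\label{half}
Every $\cA$-function $\varphi$ with $\varphi+\iota\varphi=\chi_\Omega$ is $\cA$-balanced.
\end{lemma}

\begin{proof}
Let $C_*$ be the normalized complex of ordered simplices: $C_k$ is generated by the $(k+1)$-tuples of points of $\R^d$, those with two equal consecutive entries being zero. Let $P_*$ be the complex of polyhedral chains, modulo subdivision, generated by the oriented $\cA$-polytopes of all dimensions. Let $\gamma\in\Gamma$ act on both by $\det(\gamma)\gamma_*$. Then $P_d$ is the module of $\cA$-functions, and $C_k$ is a free $\Z[\Gamma]$-module for $k\ge1$.

Call an intersection of hyperplanes with normals in $\cA$ a flat, and count $\R^d$ as one. A reduced cycle of $P_*$ lying in a flat bounds in that flat, since it is cellular for some subdivision of a large $\cA$-polytope of the flat. By induction on the degree we get an equivariant chain map $\sigma:C_*\to P_*$ which is the identity in degree $0$ and sends each tuple into the smallest flat containing it. Define $\sigma_0$ in the same way with $\cA_0$ in place of $\cA$. The same induction gives an equivariant homotopy $\Theta$, with $\sigma-\sigma_0=\partial\Theta+\Theta\partial$.

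For an oriented face $F$ of $\Omega$, let $\beta(F)\in C_*$ be its barycentric subdivision, formed with centroids. Then $\sigma\beta(F)=F$. Indeed, by induction on the dimension, these are top-dimensional chains of the same flat with the same boundary.

If $\gamma\in\Gamma$ is an involution and $c$ lies in a free module, then $\gamma c=\pm c$ implies that $c$ is in the range of $1\pm\gamma$. Thus $\beta(\Omega)=(1+\iota)b$ for some $b\in C_d$. Let $F$ run over one facet from each opposite pair. The chain $\partial b-\sum_F\beta(F)$ is annihilated by $1+\iota$. By (ii), the reflection in the centre of $F$ multiplies $\beta(F)$ by $(-1)^d(-1)^{d-1}=-1$. So $\partial b$ is a sum of elements $(1-\gamma)c$. Since $P_{d+1}=0$, the function $\sigma b=\sigma_0b+\Theta\partial b$ is balanced.

Finally $\psi=\varphi-\sigma b$ is odd, so $\psi=(1-\iota)(\psi\chi_{\{x_1>0\}})$.
\end{proof}

\subsection{Positions and moves}

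\begin{definition}
A {\bf position} is a finite list of $\cA$-sets, called {\bf sheets}, each with a sign. Its {\bf sum} is the signed sum of their indicators. A {\bf move} chooses a positive sheet $A$, a negative sheet $B$ and $\gamma\in\Gamma$, and replaces these sheets by $A\setminus\gamma^{-1}B$ and $B\setminus\gamma A$. A position {\bf reduces} to those reached from it by finitely many moves.
\end{definition}

Empty sheets are dropped. Since $\gamma$ is arbitrary, we may replace a sheet by its image under $\Gamma$ at any time. All these operations change the sum by terms $(1-\gamma)\varphi$, so they preserve its integral and the property of being balanced. Several parts of one sheet may be treated as separate sheets, provided that the moves made between parts create no other overlaps. We write $\pm A$ for two copies of $A$ with opposite signs.

Let $L$ be a discrete group of translations with a translation-invariant total order. To {\bf pour} $A$ into $B$ is to make, in increasing order, the finitely many moves $l\in L$ for which $A+l$ meets $B$. Suppose that a coset of $L$ meets $A$ in $a_1>\dots>a_p$ and $B$ in $b_1<\dots<b_q$. The first move that affects this coset removes exactly $a_1$ and $b_1$, the next one $a_2$ and $b_2$, and so on. So $A$ loses its last $\min(p,q)$ points and $B$ loses its first $\min(p,q)$ points.

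\begin{lemma}\label{absorb}
Let $L$ be an ordered full lattice, $X$ a position with sum $f$, and $C'\subset C$ two $\cA$-sets such that $M=f^L+\chi_{C'}^L$ satisfies $0\le M\le\chi_C^L$. Then $X$ together with $\pm C,\pm C'$ reduces to the two sheets $+(C\setminus C')$ and $-W$, where $W$ is obtained from $C$ by deleting its first $M$ points in each coset. The periodization of the sum does not change.
\end{lemma}

\begin{proof}
Pour $+C'$ and each positive sheet of $X$ into each negative sheet of $X$. As $M\geq0$, these negative sheets disappear, and $M$ positive points remain in each coset. Pour them into $-C$. Then cancel $-C'$ against $+C$.
\end{proof}

If $\int f=0$, the hypothesis holds for any two distinct concentric cubes and any sufficiently fine lattice.

\begin{remark}\label{cyl}
We also use positions in $\G'=\R\times\T^{d-1}\times\Z$, where the last coordinate is called the {\bf level}. Sheets are finite unions of images of $\cA$-polytopes in the levels, and moves use the maps $(x,k)\mapsto(\pm x+g,k+t)$. The sum is the function on $\R\times[0,1)^{d-1}\subset\R^d$ obtained by adding over the levels, and moves again change it by terms $(1-\gamma)\varphi$. Making all the moves of a lattice, in any order, exhausts one of the two sheets in each coset. So Lemma \ref{absorb} holds in $\G'$ with some unspecified $W\subset C$.
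\end{remark}

\section{Balanced positions and boxes}\label{Can}

A {\bf seed} of size $\delta$ is the pair of sheets $\pm\delta\Omega$. This section proves the following statement.

\begin{proposition}\label{game}
There is $q=q(\Omega)$ with the following property. Let $X$ be a position in $\R^d$ whose sum is $\cA$-balanced and has integral zero, and let $\delta>0$. Then $X$ together with $q$ seeds of size $\delta$ reduces to one positive and one negative sheet, both $\cA_0$-sets.
\end{proposition}

The point is that $q$ depends neither on $X$ nor on $\delta$. Note that $q$ is unchanged by a diagonal change of variables.

\subsection{What seeds can produce}

Call $Y$ {\bf obtainable} if a number of seeds of size $\delta$, bounded in terms of $\Omega$ alone, reduces to $\pm Y$. Suppose that $A$ and $B$ are obtainable and that some moves take $(+A,-B)$ to $(+A',-B')$. Then $A'$ is obtainable: repeat the moves on $(-A,+B)$ and cancel $\pm B'$. We apply this rule only a bounded number of times.

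Given $\nu\in\cA$, we use coordinates $x=(y,z)$, where $z=\langle x,\nu\rangle$ and $y$ consists of $d-1$ suitable standard coordinates. Let $Q_r=\{|y|_\infty\le r,\ |z|\le r\}$.

\begin{lemma}\label{print}
There is $c=c(\Omega)>0$ for which the following sets are obtainable:
\begin{enumerate}
\item[(a)] every $\cA$-polytope of diameter at most $c\delta$;
\item[(b)] every set $\bigcup_{p\in E^{d-1}}\big(A_p+(\ell p,0)\big)$, where $E\subset\{1,\dots,n\}$ has no three-term progression, $n\ell\le c\delta$, and the $A_p\subset Q_{c\ell}$ are $\cA$-polytopes, possibly empty.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\delta=1$ and place the polytope in $B(0,c)$. Choose $r$ such that each facet has a point within distance $3r$ of which $\Omega$ is a half-space. Every $p\neq0$ is interior to a translate of $\Omega$ that misses $0$. By compactness, if $c$ is small, a fixed finite family of translates covers $\Omega\setminus B(0,r)$ and misses $B(0,c)$. Remove these from $\Omega$, using a new seed each time. On what remains a seed acts as a half-space, so $2\#\cA$ more seeds cut out the polytope.

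(b) Let $Z=\{|y|_\infty\le2n\ell,\ |z|\le\ell\}$, let $\mu\in\cA\setminus\{\nu\}$, and let $T$ be a union of $k=O(n)$ disjoint intervals of equal length $t$, lying within $O(n\ell)$ of $0$. We claim that if $A\subset Z$ is obtainable, then so is $A\cap\{\langle x,\mu\rangle\in T\}$.

Take as coordinates $\langle x,\mu\rangle$, $z$, and $d-2$ standard ones. By (a), after decreasing $c$, we can obtain a block $[-R,R]\times[-\ell,\ell]\times[-R,R]^{d-2}$ containing $Z$, with $T\subset[-R,R]$ and $R=O(n\ell)$. We can also obtain the plate $[0,t]\times[0,2k\ell]\times[-R,R]^{d-2}$. For each interval of $T$ in turn, lower the plate into the block over that interval until its current bottom is at $z=-\ell$, and make the move. This cuts $k$ slots in the block. Removing the slotted block from $A$ proves the claim.

Applying the claim to the coordinates of $y$, we obtain the array of cubes $Q_{c\ell}+(\ell p,0)$, $p\in E^{d-1}$, and the array of cubes $Q_{\ell/10}-(\ell p,0)$. Let $K_\nu$ be the second array. For $\mu\ne\nu$, let $K_\mu$ be its intersection with $\{\langle x,\mu\rangle\in T\}$, where $T$ consists of alternate intervals of length $c_1\ell$, with $c_1$ a small constant. For either sign, every cube of $K_\mu$ then contains a point within distance $c_2\ell$ of which $K_\mu$ is a half-space with outer normal $\pm\mu$. Take $c$ much smaller than $c_2$.

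We can now cut the cube at $\ell p$ along any hyperplane normal to $\mu$, using the cube of $K_\mu$ at $-\ell p$. The translation needed is $(2\ell p,0)$, up to an error in $Q_{\ell/5}$. It brings the cube at $-\ell p'$ into contact with the cube at $\ell p''$ only if $p'+p''=2p$, which forces $p'=p''=p$. (This use of progression-free sets goes back to \cite{RS}.) So the cubes can be cut independently, and we cut each one down to $A_p$.
\end{proof}

\begin{lemma}\label{mult}
Given $k$ and $\delta$, there are $\delta',\rho>0$ such that a number of seeds of size $\delta$, bounded in terms of $\Omega$, can play the role of $k$ seeds of size $\delta'$, as long as the other sheets that are moved have diameter less than $\rho$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{print}(b) with $E=\{4^i:1\le i\le2k\}$, and put $u=(\ell,\dots,\ell,0)$. For small $\ell$ and $\delta'$ we obtain
$$Y=\bigcup_{i\le k}(\delta'\Omega+4^iu),\qquad Y'=\bigcup_{k<j\le2k}(\delta'\Omega+4^ju).$$
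For each fixed sign, the numbers $4^j\pm4^i$ are distinct. So a move that joins a component of $Y$ to a component of $Y'$ creates no other overlap, and a sheet of small diameter meets at most one component. Cancel $-Y$ against $+Y'$, one component at a time. The components of $+Y$ and $-Y'$ are the new seeds.
\end{proof}

\subsection{Removing one direction}

Proposition \ref{game} follows by applying the next lemma once for each element of $\cA\setminus\cA_0$.

\begin{lemma}\label{round}
Let $\nu\in\cB\setminus\cA_0$ and $\cB'=\cB\setminus\{\nu\}$. Let $X$ be a position of $\cB$-sets whose sum is $\cB$-balanced and has integral zero. With a number of seeds bounded in terms of $\Omega$, of any given size, $X$ reduces to one positive and one negative $\cB'$-set, whose sum is $\cB'$-balanced and has integral zero.
\end{lemma}

\begin{proof}
Use the coordinates $(y,z)$ attached to $\nu$, and call the hyperplanes $z=\mathrm{const}$ horizontal. For a $\cB$-function $\varphi$, let $\kappa(\varphi)$ be the sum of the jumps of $z\mapsto\int\varphi(y,z)\,dy$. The functional $\kappa$ is translation invariant, changes sign under $\iota$, and vanishes on $\cB'$-functions.

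\smallskip
\emph{Step 1: making $\kappa$ vanish.} By Lemmas \ref{absorb} and \ref{print}(a), we may assume that $X$ consists of $+(C\setminus C')$ and $-W$, where $C'\subset C$ are small axis-parallel cubes and $W\subset C$. By continuity there is a box $B=C\cap\{x_1<t\}$ with $\kappa(\chi_{W\cap B})=\kappa(\chi_{W\setminus B})$. Obtain $\pm B$, cancel $W\cap B$ against $+B$, and reflect the sheet $B\setminus W$. The sum $f$ of the new position satisfies $\kappa(f)=0$.

Since $1-\tau_g\iota=(1-\iota)+(1-\tau_g)\iota$, we can write
\begin{equation}\label{cert}
f=\varphi_0+\sum_i(1-\tau_{g_i})\varphi_i+(1-\iota)\varphi_*,
\end{equation}
where $\varphi_0$ is an $\cA_0$-function and the others are $\cB$-functions. Necessarily $\kappa(\varphi_*)=0$.

From now on $N\to\infty$, and implied constants may depend on these data but not on $N$. In the coordinates $(y,z)$ put
$$h=N^{-1/2},\qquad L'=N^{-1}\Z^{d-1}\times\{0\},\qquad L=N^{-1}\Z^{d-1}\times h\Z,$$
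and order $L$ lexicographically, with $z$ first. Call a function \emph{simple} if it is an integer-valued, $h$-periodic function of $z$ alone with $O(1)$ jumps per period.

\smallskip
\emph{Step 2: removing most of the horizontal faces.} As $\kappa(f)=0$, the function $\int f(y,z)\,dy$ is a combination of indicators of bounded intervals plus a function to which \eqref{poisson} applies. Its integral is zero. Counting points of $L'$ in a horizontal slice gives an error $O(N^{d-2})$, and there are $O(1/h)$ slices. Therefore
$$f^L=N^{d-1}s(z)+O(N^{d-3/2}),$$
where $s$ is a bounded $h$-periodic step function with $O(1)$ jumps per period.

Choose $b\in N^{-1}\Z$ and $R\in h\Z$ with $b^{d-1}\asymp N^{-1/4}$ and $R\asymp N^{-1/8}$. Now let
$$\Delta=[0,b]^{d-1},\quad C=\Delta\times[0,2R],\quad C'=\Delta\times[0,R],\quad n_0=(bN)^{d-1}\asymp N^{d-5/4}.$$
Since $\chi_{C'}^L=n_0R/h\asymp N^{d-7/8}$, Lemma \ref{absorb} applies and leaves $+(C\setminus C')$ and a new sheet $-W$. Their diameters tend to zero. By Lemma \ref{mult}, we may from here on use any number of seeds that is independent of $N$.

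A point $(y,z)\in C$ is preceded in its coset by between $n_0(z/h-1)$ and $n_0(z/h+1)$ points of $C$. On the other hand,
$$M=n_0\big(\zeta(z)/h+o(1)\big),\qquad \zeta(z)=R+hN^{d-1}s(z)/n_0 .$$
So the point is in $W$ if $z>\zeta(z)+2h$, and not in $W$ if $z<\zeta(z)-2h$. The function $\zeta$ takes $O(1)$ values. Divide $C$, at heights in $h\Z$, into $O(1)$ layers of thickness $O(h)$ and $O(1)$ boxes $B=\Delta\times I$, with each $I$ at distance more than $2h$ from these values. Then
$$W\cap B=\Delta\times\{z\in I:\zeta(z)<\inf I\}.$$

For each such $B$, obtain $\pm B$ and cancel $W\cap B$ against $+B$. What remains of $+B$ is a finite stack of boxes with base $\Delta$. Cancel these from the top down, each against the current bottom of $-B$. The effect is to replace $W\cap B$ by a single box with base $\Delta$.

Let $f_1$ be the new sum. The periodization of a box with base $\Delta$, or of any subset of one of the thin layers, has oscillation $O(n_0)$. As $f_1^L$ has mean zero,
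\begin{equation}\label{f1}
f_1^L=O(N^{d-5/4}),\qquad f_1^L-f^L\ \text{ is simple.}
\end{equation}

\smallskip
\emph{Step 3: describing what is left.} Call a function \emph{small} if it is a signed sum of $O(N^{d-5/4})$ indicators of $\cB$-polytopes of diameter $O(1/N)$, all lying within $O(1/N)$ of $O(1)$ horizontal hyperplanes. The periodization of a small function is $O(N^{d-5/4})$. We claim that
\begin{equation}\label{goal}
f_1^L=\psi^L+\sum_{i}\big((1-\gamma_i)J_i\big)^L,
\end{equation}
where $\psi$ is $\cB'$-balanced, the sum has $O(1)$ terms, $\gamma_i\in\Gamma$, and each $J_i$ is small.

Write $F\simeq F'$ if $F-F'$ is a simple function plus the periodization of a $\cB'$-balanced function. This relation is $\Gamma$-invariant. Let $D$ be an $\cA_0$-set which is a fundamental domain for the integer lattice of the coordinates $(y,z)$. Let $H=\{z<0\}$, and let $H^\flat$ be the union of the sets $N^{-1}(D+l)$ over the points $l$ of that lattice with negative last coordinate. Then $H^\flat$ is $L'$-periodic, is locally an $\cA_0$-set, and agrees with $H$ outside $|z|\le O(1/N)$.

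Let $\omega$ be the restriction of $\chi_H-\chi_{H^\flat}$ to $y\in[0,1/N)^{d-1}$. For every $g$,
\begin{equation}\label{slab}
\big((1-\tau_g)\omega\big)^{L'}=(1-\tau_g)\chi_H-(1-\tau_g)\chi_{H^\flat}.
\end{equation}
The first term is, up to sign, the indicator of a horizontal slab. The second is the $L'$-periodization of an $\cA_0$-function. Hence $(\tau_g\omega)^L\simeq\omega^L$.

A $\cB$-polytope has the form $A\cap\{z_1\le z\le z_2\}$, where $A$ is a $\cB'$-polytope. Its indicator is $\chi_A\cdot(\tau_{(0,z_2)}-\tau_{(0,z_1)})\chi_H$. Substitute $\chi_H=\chi_{H^\flat}+\omega^{L'}$. The part with $H^\flat$ is a $\cB'$-function. Since $A$ has no horizontal facet, only $O(N^{d-2})$ of the translates of $\omega$ meet $\partial A$, and these contribute a small function. The number of translates at height $z_j$ that lie inside $A$ is $N^{d-1}\int\chi_A(y,z_j)\,dy+O(N^{d-2})$. By linearity, each $\varphi$ in \eqref{cert} can be written as
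$$\varphi=\varphi^\flat+\sum_k a_k\tau_{v_k}\omega+J,\qquad \sum_ka_k=-\kappa(\varphi)N^{d-1}+O(N^{d-2}),$$
with $\varphi^\flat$ a $\cB'$-function, $a_k\in\Z$, and $J$ small. The vectors $v_k$ have $O(1)$ different heights, so the periodization of the middle term is $\simeq(\sum a_k)\omega^L$.

After applying $1-\tau_g$, this middle term becomes $\simeq0$. For $\varphi_*$, the function $(\sum a_k)\omega$ is itself small, because $\kappa(\varphi_*)=0$. In view of \eqref{cert} and \eqref{f1}, this proves \eqref{goal} up to an additional simple function $S$.

The function $\psi^L$ does not jump across horizontal hyperplanes, and $f_1^L$ and the $J_i^L$ are $O(N^{d-5/4})$. So the jumps of $S$ are $O(N^{d-5/4})$. Thus $S$ is an integer constant plus $O(1)$ periodized slabs with integer coefficients $O(N^{d-5/4})$. By \eqref{slab} and Remark \ref{fund}, $S$ itself has the form of the right side of \eqref{goal}. The claim follows.

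\smallskip
\emph{Step 4: cancelling the small terms.} Splitting the $J_i$, we may assume that in each of them the polytopes have a common sign and lie near a single horizontal hyperplane. Apply Lemma \ref{print}(b) with $\ell$ a large fixed integer multiple of $1/N$, with $n\asymp N$, and with $E$ from Theorem \ref{Beh}. There are $N^{d-1-o(1)}$ places, which is more than we need. We obtain $\pm Y_i$ with $\chi_{Y_i}^L=|J_i|^L$.

Apply $\gamma_i$ to the positive copy if $J_i\ge0$, and to the negative copy otherwise. By \eqref{goal}, the sum of the position now has periodization $\psi^L$, and $\psi^L=O(N^{d-5/4})$.

Apply Lemma \ref{absorb} once more, with concentric axis-parallel cubes $C'\subset C$ of sides $N^{-1/(4d)}$ and $2N^{-1/(4d)}$. This is allowed because $\chi_{C'}^L$ and $\chi^L_{C\setminus C'}$ are $\asymp N^{d-3/4}$. The resulting sheet $W$ is determined by $\psi^L$ and by translates of $C$ and $C'$, so it is a $\cB'$-set. The new sum is $\cB'$-balanced by Remark \ref{fund}. Finally, cancel the unused seeds.
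\end{proof}

\section{Symmetric polytopes and Riesz bases}\label{Rie}

\subsection{From moves to frequencies}

Let $m=\chi_\Omega^{\Z^d}$. Suppose for now that $K=|\Omega|$ is an integer and that $|m-K|<K/2$. In $\G=\T^d\times\Z$, define the {\bf excess} and the {\bf deficit}
$$U=\{(x,k):0\le k<m(x)-K\},\qquad V=\{(x,k):m(x)-K\le k<0\}.$$
Both are empty exactly when $\Omega$ multi-tiles by $\Z^d$.

\begin{definition}
Let $A,B\subset\G$, $g\in\T^d$ and $t\in\Z$. Call $a\in A$ and $b\in B$ partners if $b-a=(\pm g,t)$. If almost every point has at most one partner, the removal of all points that have a partner is a {\bf symmetric move} on $(A,B)$.
\end{definition}

Both signs of $g$ appear because the frequencies have to be real.

\begin{proposition}\label{analytic}
Suppose that finitely many symmetric moves take $(U,V)$ to a pair $(U',V')$ of $\cA_0$-sets, each contained in a single level. Then $L^2(\Omega)$ has a Riesz basis of exponentials.
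\end{proposition}

\begin{proof}
\emph{Step 1: an invertible convolution.} By Theorem \ref{KN}, there are $\Lambda^+,\Lambda^-\subset\Z^d$ that give Riesz bases for $U'$ and $V'$ respectively, viewed as subsets of $\T^d$. For a function $u$ on $\G$ write $u_k=u(\cdot,k)$. For $c\in\ell^2(\Lambda^-)$ and $j\ge0$, put $Gc(x,-j-1)=2^j\sum c_ne_n(x)$.

Given $A\subset U$, $B\subset V$, and a finite real combination $\Phi$ of the operators $S_{g,t}=\tau_{(g,t)}+\tau_{(-g,t)}$, consider
\begin{equation}\label{op}
(u,c)\longmapsto\Big(\chi_B(\Phi u+Gc),\ \Big\{\sum_k\hat u_k(n)\Big\}_{n\in\Lambda^+}\Big)
\end{equation}
as a map from $L^2(A)\oplus\ell^2(\Lambda^-)$ to $L^2(B)\oplus\ell^2(\Lambda^+)$. For $(U',V')$ and $\Phi=0$ it is invertible.

Suppose that the symmetric move $(g,t)$ takes $(A,B)$ to $(A',B')$, and that $\Phi'$ makes \eqref{op} invertible for $(A',B')$. The operator $\chi_BS_{g,t}\chi_A$ vanishes on $L^2(A')$ and maps $L^2(A\setminus A')$ isomorphically onto $L^2(B\setminus B')$. With $\Phi=\Phi'+\lambda S_{g,t}$, the parameter $\lambda$ enters \eqref{op} only in that block. As $\lambda\to\infty$, the block is invertible and its Schur complement tends in norm to the operator for $(A',B')$. So \eqref{op} is invertible for large $\lambda$.

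By induction, some $\Phi$ makes \eqref{op} invertible for $(U,V)$. The $n$-th Fourier coefficient of $\Phi u$ at level $-j-1$ is $\sum_kb_{j+k}(n)\hat u_k(n)$, where the $b_s$ are bounded \emph{real} sequences.

\smallskip
\emph{Step 2: sampling polynomials.} Let $\mathcal H$ be the space of functions $v(x,t)=\sum_{k<m(x)}v_k(x)t^k$ with $v_k\in L^2(\{m>k\})$, and let $\hat v(n,t)$ denote Fourier coefficients in $x$. We construct finite sets $Z_n\subset\R$, uniformly bounded in size and magnitude, such that
\begin{equation}\label{sample}
v\longmapsto\{\hat v(n,t):n\in\Z^d,\ t\in Z_n\}
\end{equation}
is an isomorphism from $\mathcal H$ onto $\ell^2$.

Put $t_i=i+1$ and $P(t)=\prod_{i=1}^K(t-t_i)$. Solve the Vandermonde system $\sum_{i=1}^Ka_i(n)t_i^s=b_s(n)$, $0\le s<K$. Its solutions are real and bounded. Let $Z_n$ consist of the points $t_i+\eps a_i(n)$, $1\le i\le K$, with two changes: omit the point with $i=1$ if $n\in\Lambda^-$, and add the point $1$ if $n\in\Lambda^+$.

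Divide with remainder, $v=Pu+\eps r$ with $\deg r<K$. The coefficients of $u$ form an arbitrary element of $L^2(U)$. The remainder is described by
$$r_j(x)=\sum_{i=1}^K\frac{r(x,t_i)\,t_i^j}{P'(t_i)},\qquad0\le j<K,$$
which are the coefficients of $t^{-j-1}$ in $r/P$. The condition $\deg r<m(x)$ says exactly that $r_j(x)=0$ when $(x,-j-1)\in V$. Up to errors $O(\eps)$ in operator norm,
\begin{align*}
\eps^{-1}\hat v\big(n,t_i+\eps a_i(n)\big)&=\hat r(n,t_i)+a_i(n)P'(t_i)\hat u(n,t_i),\\
\hat v(n,1)&=P(1)\sum_k\hat u_k(n).
\end{align*}

As far as invertibility is concerned, omitting the sample $i=1$ for $n\in\Lambda^-$ is the same as keeping it and adding to it a new unknown $P'(t_1)c_n$. Set $c_n=0$ for other $n$. Multiply the $i$-th sample by $t_i^j/P'(t_i)$ and add over $i$. This invertible transformation gives
$$\hat r_j(n)+\sum_k\Big(\sum_ia_i(n)t_i^{j+k}\Big)\hat u_k(n)+2^jc_n,\qquad0\le j<K.$$
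The $r_j$ vanish on $V$ and are free elsewhere, so only the restriction to $V$ matters. There $j+k<K$, and what remains is \eqref{op}, up to the nonzero factor $P(1)$. Thus the limit operator is invertible, and so is \eqref{sample} for small $\eps$.

\smallskip
\emph{Step 3: from polynomials to exponentials.} Choose $\beta\in\R^d$ with $\langle\beta,l\rangle\neq0$ for all nonzero $l\in\Z^d$. For $f\in L^2(\Omega)$ and $0<\eta<1$, set
$$v_k(x)=\frac{(-2\pi i\eta)^k}{k!}\sum_{p\in\Omega\cap(x+\Z^d)}f(p)\langle\beta,p\rangle^k,\qquad k\geq0.$$
Then $\hat f(n+\eta t\beta)=\sum_{k\ge0}t^k\hat v_k(n)$.

The $m(x)$ nodes $\langle\beta,p\rangle$ are uniformly bounded and uniformly separated, so their Vandermonde matrices are uniformly invertible. It follows that $f\mapsto v=\sum_{k<m(x)}v_kt^k$ is an isomorphism onto $\mathcal H$, and that
$$|v_k(x)|\le\eta\,\frac{C^k}{k!}\max_{j<m(x)}|v_j(x)|\qquad\text{for }k\ge m(x),$$
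with $C$ independent of $\eta$. By Parseval's identity, the map $v\mapsto\{\hat f(n+\eta t\beta):n\in\Z^d,\ t\in Z_n\}$ differs from \eqref{sample} by $O(\eta)$ in norm. For small $\eta$ it is an isomorphism, and $\Lambda=\{n+\eta t\beta:n\in\Z^d,\ t\in Z_n\}$ gives a Riesz basis.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to choose the lattice, to pass from symmetric moves to ordinary ones, and to find seeds inside $U$ and $V$. Fix an integer $N$, large in terms of $\#\cA$ and of the numbers of seeds in Proposition \ref{game} and Lemma \ref{print}(a).

\smallskip
\emph{Step 1: the lattice.} Let $c_\mu=\max_\Omega\langle x,\mu\rangle$. Choose a small $h_1$ such that the fractional part $\theta$ of $c_{\be_1}/h_1$ is slightly less than $1/4$, so that $w=\frac12-2\theta$ satisfies $N<\theta/w<N+1$. Choose $h_2,\dots,h_d$ much smaller than $h_1$, with $K=|\Omega|/(h_1\cdots h_d)$ an integer. After a small perturbation that preserves the product, we also have
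\begin{equation}\label{generic}
c_\mu\notin\sum_i\Q\,h_i\mu_i\qquad(\mu\in\cA).
\end{equation}
Rescale the axes so that the lattice $\prod h_i\Z$ becomes $\Z^d$.

Before rescaling, the volume of the slice $\Omega\cap\{x_1=t\}$ is a positive multiple of $\chi_{[-c_{\be_1},c_{\be_1}]}(t)$ plus a function as in \eqref{poisson}. Counting lattice points slice by slice gives
$$m(x)-K=H\big(\chi_{[-\theta,\theta]}(x_1)-2\theta+o(1)\big),\qquad|x_1|\le\tfrac12,$$
with $H\asymp h_1K$. Here $o(1)$ stands for $O(h_1+\max_{i\ge2}h_i/h_1)$, which we take very small in terms of $N$. In particular $|m-K|<K/2$. Note that $m$ is even.

\smallskip
\emph{Step 2: separating the two halves.} The set $U$ lies over $|x_1|<\theta$ and has height about $(1-2\theta)H$. The set $V$ lies over the complementary arc and has depth about $2\theta H$.

Pour $U$ into $V$ along the levels, using $g=\be_1/2=-g$. This removes $V$ except over $\theta<|x_1|<\theta+w$, and lowers the height of $U$ to
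$$\alpha(x)=m(x)+m(x+\be_1/2)-2K=(1+o(1))Y,\qquad Y=2wH.$$
Pour again, using $g=\pm\theta\be_1$. This pairs only the strip $0<x_1<w$ with $\theta<x_1<\theta+w$, and their mirror images, so these are symmetric moves. We are left with
\begin{align*}
U_+&=\{w<x_1<\theta,\ 0\le k<\alpha(x)\},\\
V_+&=\{\theta<x_1<\theta+w,\ -\alpha'(x)\le k<0\},\qquad \alpha'\ge(N-2)Y,
\end{align*}
and their mirror images $U_-,V_-$ under $x\mapsto-x$.

The first coordinates of $V_+-U_+$ and of $V_+-U_-$ lie in $(0,\theta)$ and $(\theta+w,\frac12)$. These two arcs and their negatives are pairwise disjoint. Therefore every move on the position $(+U_+,-V_+)$ in $\G'$, made together with its mirror image, is a symmetric move. A move with a reflection corresponds to translating $U_-$ onto $V_+$.

Up to terms $(1-\gamma)\varphi$, the sum of this position is the restriction of $m-K$ to $(0,\frac12)\times[0,1)^{d-1}$. Indeed, the halves of $U$ and $V$ over $0<x_1<\frac12$ have lost congruent parts at each move. In the same sense, the restriction of $m$ is equivalent to the indicator of $\Omega\cap\{x_1\in(0,\frac12)+\Z\}$. So the sum has integral zero, and it is $\cA$-balanced by Lemma \ref{half}.

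\smallskip
\emph{Step 3: making many sheets.} Let $\Sigma_j=\{jw<x_1<(j+1)w\}$. For $1\le i\le N/5$, make two moves, translating only in $x_1$ and in the level. The first places $\Sigma_{4i}$ exactly over $V_+$, with level $0$ at level $-\lfloor2iY\rfloor$. The second places $\Sigma_{4i+1}$ there, with level $0$ at level $-\lfloor2iY\rfloor+\lfloor Y/2\rfloor$.

These moves empty $U_+$ over $\Sigma_{4i}$ and lower its height over $\Sigma_{4i+1}$ to $\alpha(x-w\be_1)-\lfloor Y/2\rfloor$. They also open a gap of more than $1.4Y$ empty levels in $V_+$. The empty strips of $U_+$ are as wide as $V_+$, and the gaps of $V_+$ are higher than $U_+$. So any move joins at most one piece of $U_+$ to at most one piece of $V_+$, and we treat the pieces as separate sheets.

Each piece lying between two consecutive strips or gaps has the following properties.
\begin{enumerate}
\item[(a)] It lies in $I\times\T^{d-1}\times J$ and contains $I\times\T^{d-1}\times J'$, for intervals with $w\le|I|\le3w$, $\#J\le2Y$ and $\#J'\ge Y/3$.
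\item[(b)] For each $\mu\in\cA$ and each sign, it coincides near some point of some level with a half-space of outer normal $\pm\mu$.
\item[(c)] No nonzero translation preserves it.
\end{enumerate}

Property (a) is immediate, and so is (b) for $\mu=\be_1$. Over each strip of width $w$, one end of the piece is flat and the other is the graph of an $x_1$-translate of $\alpha$ plus a constant. Now $\alpha+2K$ is a sum of indicators of rational translates of $\Omega$. If $\mu\ne\be_1$, the translates of the two facets with normals $\pm\mu$ meet every strip, since $h_1$ was small. By \eqref{generic}, translates of opposite facets are never coplanar, so their jumps do not cancel. This proves (b).

For (c), a period has no component in $x_1$ or in the level, because the piece is bounded. It has none in $x_i$ for $i\ge2$, because the faces with outer normal $\be_i$ all lie in one subtorus $x_i=\mathrm{const}$.

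\smallskip
\emph{Step 4: making seeds.} We show that such a piece $A$ can be reduced to $\delta\Omega$, for all small $\delta$, using $19+2\#\cA$ untouched pieces of the opposite sign. Choose $r<1/20$ such that the half-spaces in (b) extend to radius $3r$. Different levels are regarded as being at distance at least $1$.

Let $B$ be one of these pieces. By (c) and compactness, there is $\eta>0$ such that $|B\setminus(B+v)|\ge3\eta$ whenever $|v|\ge r$. By (a), eighteen other pieces suffice to remove all of $A$ except a thin slab along its left wall. So we may assume $0<|A|<\eta$.

Fix an interior point $a$ of $A$, and a metric neighbourhood $\tilde B$ of $B$ with $|\tilde B\setminus B|<\eta$. Make all the moves between $A$ and $B$ given by vectors $v$ of a fine lattice of $\G'$ for which $a+v\notin\tilde B$. A neighbourhood of $a$ survives. Suppose that a point $p$ with $|p-a|\ge r$ survives. Then every point of its coset in $B\setminus(\tilde B+p-a)$ has been cancelled against a different point of $A$ in that coset. That set has measure at least $2\eta$, while $|A|<\eta$, so this is impossible for a fine enough lattice.

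Thus $A$ now lies within distance $r$ of $a$. By (b), $2\#\cA$ more pieces cut it down to $a+\delta\Omega$.

\smallskip
\emph{Step 5: conclusion.} By the choice of $N$, Step 4 provides all the seeds that we need. Each seed is a small set in a single level, and we regard it as a subset of $\R^d$. The other sheets have an $\cA$-balanced sum with integral zero. By Lemma \ref{print}(a) and Remark \ref{cyl}, we absorb them into small cubes. We now have a position in $\R^d$, and Proposition \ref{game} reduces it to one positive and one negative $\cA_0$-set. Each is part of a seed, so it lies in a single level, as does its union with its mirror image. Proposition \ref{analytic} completes the proof. \qed

\section{Riesz bases and symmetry}\label{Con}

To finish the proof of Theorem \ref{char}, let $\Omega$ be a bounded open convex set with a Riesz basis $E(\Lambda)$. Such bases are stable under uniformly small displacements of the frequencies (see \cite[Section 2]{DL}). After rounding and dilating, we may assume $\Lambda\subset\Z^d$ and $\Omega\subset[-\frac1{10},\frac1{10}]^d$.

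Let $P$ be the orthogonal projection of $L^2(\T^d)$ onto the closed span of $E(\Lambda)$. One orthogonal projection maps the range of another isomorphically onto its own range exactly when their distance is less than one. Since $P$ commutes with translations,
\begin{equation}\label{dist}
\|P-\chi_{\Omega+g}\|=c<1\qquad\text{for all }g.
\end{equation}

The first lemma uses the stationary projections of Ortega-Cerd\`a \cite{OC}.

\begin{lemma}
$\Omega$ is a polytope.
\end{lemma}

\begin{proof}
Give the orbit closure $\Sigma\subset\{0,1\}^{\Z^d}$ of $\chi_\Lambda$ an invariant probability measure. By strong limits, the bound $c$ in \eqref{dist} holds for every $\omega\in\Sigma$. So it holds on $L^2(\Sigma\times\Z^d)$, between multiplication by $\omega(n)$ and convolution with $\hat\chi_\Omega$. Change variables by $(\omega,n)\mapsto(\omega(\cdot+n),n)$ and take Fourier series in $n$. We get
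$$\|p-\cE(\Omega-\theta)\|\le c\qquad\text{for a.e. }\theta,$$
where $p$ is multiplication by $\omega(0)$ on $L^2(\Sigma)$ and $\cE$ is the spectral measure of the shifts. Since $\Omega$ is open, Fatou's lemma gives
\begin{equation}\label{ker}
\|\cE(\Omega-\theta)\xi\|\le c\|\xi\|\qquad\text{for all }\theta\text{ and all }\xi\in\ker p.
\end{equation}

For a.e. $\theta\notin\Omega$ there is $\zeta$ in the range of $\cE(\Omega-\theta)$, of bounded norm, with $p\zeta=p1$. Then $\xi=1-\zeta$ lies in $\ker p$, and $\langle\xi,1\rangle=1$. Let $\theta\to x\in\partial\Omega$ and take weak limits. We obtain uniformly bounded $\xi_x\in\ker p$, with $\langle\xi_x,1\rangle=1$ and spectrum in $\overline\Omega-x$.

If $\Omega$ is not a polytope, finitely many hyperplanes cannot cover $\partial\Omega$. So there are boundary points $x_j\to x$ with no $d+1$ of them in a hyperplane. Pass to a subsequence along which $\xi_{x_j}$ has a weak limit $\xi\neq0$. Its spectral measure is carried by $S=\limsup(\overline\Omega-x_j)$. Passing to further subsequences, define an orthonormal basis by letting $u_i$ be the limit direction of the component of $x_j-x$ orthogonal to $u_1,\dots,u_{i-1}$.

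Let $y\in S$, so that $y+x\in\overline\Omega$. Any outer normal $n$ at $y+x$ satisfies $\langle n,x_j-x\rangle\le0$ for infinitely many $j$. Hence the first nonzero number among the $\langle n,u_i\rangle$ is negative. Put
$$\theta=x+\eps_1\big(u_1+\eps_2(u_2+\dots+\eps_du_d)\big).$$
By compactness of the set of unit outer normals, $y+\theta\in\Omega$ if $\eps_d,\eps_{d-1},\dots,\eps_1$ are chosen small enough, in that order. Applying Fatou's lemma $d$ times gives $\sup_\theta\|\cE(\Omega-\theta)\xi\|=\|\xi\|$, which contradicts \eqref{ker}.
\end{proof}

The second lemma compares $\Omega$ with small translates of itself, an idea from \cite{KNO}. As in \cite{GfL}, symmetry comes from Minkowski's theorem \cite[Section 8.1]{Sc}: a convex polytope is centrally symmetric if each facet has a parallel facet of the same volume.

\begin{lemma}
$\Omega$ and its facets are centrally symmetric.
\end{lemma}

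\begin{proof}
Write $\Omega=\{x:\langle x,\mu\rangle\in I_\mu,\ \mu\in\cA\}$, with one unit normal for each facet direction and with minimal intervals $I_\mu$. Let $\tr T$ be the limit, along an ultrafilter, of the averages of $\langle Te_n,e_n\rangle$ over large cubes. We have $\tr(TT')=\tr(T'T)$ when $T'$ is $P$ or a character and, by approximation in $L^2$, when $T'$ is any bounded function. So $\tr$ is a trace on the algebra these generate, and $\tr\chi_S=|S|$. We work in the associated von Neumann algebra, with $\|T\|_2^2=\tr T^*T$. Let $s\to0$, and call $T$ \emph{negligible} if $\|T\|_2^2=o(s^3)$.

Fix a smooth cutoff $\psi$, supported in $(-\frac12,\frac12)^d$ and equal to $1$ near $\overline\Omega$. A \emph{slab} is a function $\psi(x)\chi_I(\langle x,\mu\rangle)$, with $|I|=O(1)$. Consider a product of boundedly many slabs and copies of $P$. Suppose that some of its slabs have linearly independent normals, and that their widths have product $O(s^4)$. We claim that it is negligible.

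Convolve each $\chi_I$ with the Fej\'er kernel at scale $s^{100}$; this changes the product negligibly. The Fourier coefficients of each slab are then dominated by $C\Psi*\varrho$, where $\Psi=(1+|\cdot|)^{-d-1}$ and $\varrho$ is a measure on $\R\mu$ with density $O(|I|)$ and mass $O(\log\frac1s)$. The matrix of the product is dominated by the convolution kernel $C\Psi*\varrho_1*\varrho_2*\cdots$. This kernel has sum $O(\log^C\frac1s)$ and, by linear independence, supremum $O(s^4\log^C\frac1s)$. The claim follows.

Fix $\nu\in\cA$. Let $\Omega'$ be obtained by shifting the intervals $I_\mu$, $\mu\ne\nu$, by $O(s)$. Put $Q=\chi_{\Omega'}$ and $Q'=\chi_{\Omega'+s^2\nu}$. Let $A$ be the part of $Q$ where $\langle x,\nu\rangle\notin I_\nu+s^2$, and $B$ the part of $Q'$ where $\langle x,\nu\rangle\notin I_\nu$. Whenever $\|P-Q\|\le c$, the operator $\Pi=Q(QPQ)^{-1}QP$ is the projection onto the range of $Q$ along $\ker P$. By the Neumann series, a fixed polynomial $\pi(P,Q)$ approximates it as well as we like. Define
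$$R(\Omega')=A-A\,\pi(P,Q)\,B\,\pi(P,Q')\,A .$$
This operator is the identity on a subprojection of $A$ of trace at least $\tr A-\tr B$. Hence
\begin{equation}\label{rank}
\begin{gathered}
\text{if $R(\Omega')$ has norm at most $\tfrac12$ up to a negligible term,}\\
\text{then }\tr A\le\tr B+o(s^3).
\end{gathered}
\end{equation}

Suppose that $\Omega'$ is a translate of $\Omega$, and let $\Pi'$ correspond to $Q'$. From $\Pi\Pi'=\Pi$ we get $A=A\Pi\,Q'(1-Q)\,\Pi'A$. The difference $Q'(1-Q)-B$ is a sum of products, each containing a slab of width $O(s^2)$ with normal other than $\nu$. Since $A$ contains such a slab with normal $\nu$, the claim applies. For a suitable fixed $\pi$, it shows that $R(\Omega')$ has norm at most $\frac1{10}$ up to a negligible term.

Let $F^\pm$ be the faces of $\Omega$ in the directions $\pm\nu$. Taking $\Omega'=\Omega$ in \eqref{rank} gives $|F^-|\le|F^+|$ for their $(d-1)$-volumes, and replacing $\nu$ by $-\nu$ gives equality. So $\Omega$ is centrally symmetric.

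Now let $d\ge3$, and let $u\perp\nu$ be a unit vector. Form $\Omega_1$ by shifting $I_\mu$ by $s\langle u,\mu\rangle$ only for those $\mu$ in the plane spanned by $\nu$ and $u$. Put
$$D_1=R(\Omega_1)-R(\Omega),\qquad D_2=R(\Omega+su)-R(\Omega_1).$$
After telescoping, each term of $D_2^*D_1$ contains three slabs: one of width $s^2$ with normal $\nu$, one of width $O(s)$ with another normal in that plane, and one of width $O(s)$ with normal outside it. So $D_2^*D_1$ is negligible. Also $D_1+D_2$ is, up to a negligible term, an operator $T$ with $\|T\|\le\frac15$. Thus $D_1^*D_1-T^*D_1$ is negligible.

Let $e$ be the spectral projection of $|D_1|$ for $(\frac25,\infty)$. Then $\|(D_1^*D_1-T^*D_1)e\|_2\ge\frac15\|D_1e\|_2$, so $D_1e$ is negligible. Since $\|D_1(1-e)\|\le\frac25$, we may apply \eqref{rank} to $\Omega_1$.

Let $r(\pm u)$ be the $(d-2)$-volume of the face of $F^+$ in the direction $\pm u$. Passing from $\Omega$ to $\Omega_1$ changes $|F^+|$ by $s\,(r(u)-r(-u))+o(s)$. By central symmetry, it changes $|F^-|$ by the opposite amount, up to $o(s)$. The traces of $A$ and $B$ are $s^2$ times the new volumes of $F^-$ and $F^+$, up to $O(s^4)$. So \eqref{rank} gives $r(-u)\le r(u)$ for every $u$, hence equality. By Minkowski's theorem, $F^+$ is centrally symmetric.
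\end{proof}

These two lemmas and Theorem \ref{main} prove Theorem \ref{char}.

\end{document}
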